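# No prior is both minimax and computable in sparse high-dimensional linear models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Priors for sparse regression are designed with two aims: the posterior should concentrate at the minimax rate $s\log p$, and it should be computable. We prove that, unless $\mathrm{NP}\subset\mathrm{P/poly}$, these aims are incompatible. This holds for data generated from the model, on designs with arbitrarily small restricted isometry constant, where the lasso is minimax in polynomial time. It applies to every prior chosen independently of the design and the response, whatever its form, and to both ordinary and fractional posteriors. It also extends to the empirical Bayes posterior of Martin, Mess and Walker. For priors with iid coordinates we find the exact price of computability: the best possible rate is $s\log^2p$, and a discrete Laplace prior attains it.

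*Keywords and phrases:* Computational complexity; data-dependent prior; fractional likelihood; minimax rate; restricted isometry.

## 1 Introduction

Consider the regression model
$$Y=X\beta+\xi,\qquad \xi\sim \mathsf N_n(0,I),\tag{1}$$
where $X$ is $n\times p$, possibly with $p\gg n$, and the true vector $\beta^\star$ has at most $s$ non-zero entries. Suppose that $X$ is nearly an isometry on sparse vectors. Then the minimax rate for the loss $\|X(\beta-\beta^\star)\|^2$ is $s\log(p/s)$ (Raskutti et al., 2011), and the lasso attains $s\log p$ in polynomial time (Bickel et al., 2009).

A long line of work has sought a posterior distribution with the same two properties. Castillo et al. (2015) obtained the rate with spike-and-slab priors, and showed that the convenient Laplace prior misses it. Martin, Mess and Walker (2017) introduced a conjugate empirical prior in order to keep the rate and simplify computation. Continuous shrinkage priors (Song and Liang, 2023) have a similar motivation.

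Guarantees for computation are much more limited. Yang et al. (2016) prove rapid mixing under conditions that make the posterior settle on one model. Montanari and Wu (2024) treat random designs with $n$ proportional to $p$. Kumar et al. (2025, 2026) allow weak signals, with Gaussian designs and $n$ of order $s^3$ and $s^{3/2}$ respectively, up to logarithms.

The hardness results we know of are of three kinds. They use ill-conditioned designs, on which sparse estimation is itself hard (Zhang et al., 2014), or a specified class of optimization problems (Chen et al., 2019), or a prior constructed to be hard (Gupta et al., 2024). None excludes the possibility that a well-chosen prior is optimal and tractable wherever the lasso is.

In this paper we exclude it. Assuming $\mathrm{NP}\not\subset\mathrm{P/poly}$, we prove the following for designs with any fixed, small restricted isometry constant.

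1. No prior has a posterior that concentrates at the minimax rate and can be sampled in polynomial time, even crudely. The prior need not be independent, exchangeable or sparse. There is a parallel result for the posterior mean.
2. For priors with iid coordinates, the same is true of every rate $o(s\log^2p)$.
3. A discrete Laplace prior has rate $s\log^2p$ and a polynomial-time sampler.

The first result rests on a consequence of optimality. A minimax posterior must keep almost all null coefficients near zero, so a coefficient has to switch on by a jump as its signal grows. We show that, for a suitable $\beta^\star$, polynomially many such switches are undecided at once, in all possible combinations. A slight correlation among the predictors then makes the posterior solve a constraint satisfaction problem.

Two ideas are borrowed. Papadimitriou et al. (2008) used the Sauer–Shelah lemma to prove hardness for all auction mechanisms that optimize over a rich range, and we use it in a similar way. Our sampler uses the Gaussian decomposition of Bauerschmidt and Bodineau (2019).

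Section 2 describes the model, Section 3 gives the impossibility results, Section 4 gives the computable posterior, and Section 5 concludes. The longer proofs are in the Appendix.

## 2 The Bayes model

### 2.1 The design

Fix $b\ge1$, let $p=p_n$ satisfy $n\le p\le n^b$, and write $L=\log p$ and $m=\lfloor n^{1/2}\rfloor$. Let $\mathcal X(\delta)$ be the set of $n\times p$ matrices, with columns $x_j$, such that
$$(1-\delta)\|v\|^2\le\|Xv\|^2\le(1+\delta)\|v\|^2\quad\text{for all $m$-sparse }v.$$
We consider sparsity levels $1\le s\le n^{1/4}$, for which the minimax rate is of order $sL$.

### 2.2 The prior and the posterior

A prior is a $\sigma$-finite measure $\Pi$ on $\mathbb R^p$. It may depend on $n$, $p$ and $\delta$, but not on $X$ or $Y$. For fixed $\alpha\in(0,1]$ the posterior, assumed proper, is
$$\Pi^n(d\beta)\propto e^{-\alpha\|Y-X\beta\|^2/2}\,\Pi(d\beta).$$
It has *rate $s\rho^2$ on $\mathcal X(\delta)$*, where $\rho=\rho_n$, if
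$$\mathsf E_{\beta^\star}\Pi^n\{\|X(\beta-\beta^\star)\|^2>s\rho^2\}\to0\tag{2}$$
uniformly over $X\in\mathcal X(\delta)$, $1\le s\le n^{1/4}$ and $s$-sparse $\beta^\star$.

### 2.3 Computing the posterior

A *sampler with accuracy $a=a_n$* is a family of polynomial-size randomized circuits mapping $(X,Y)$ to a vector $\tilde\beta$, with the following property. For large $n$ and all $X,s,\beta^\star$ as above, $\tilde\beta$ can be coupled with a draw $\beta$ from $\Pi^n$ so that
$$\mathsf P\{\|X(\tilde\beta-\beta)\|^2\le sa\}\ge2/3.\tag{3}$$
This probability includes the randomness of $Y$ in (1), so the sampler may fail on atypical data. It may also use arbitrary precomputed information about the prior.

Inputs carry polynomially many binary places. All our constructions can be carried out to that precision, and we do not mention it again.

## 3 Limits on computable posteriors

### 3.1 Setup

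**A hard problem.** An instance of Label Cover is a bipartite graph with degrees between 1 and $d$ and edge set $\mathcal E$, with a map $\chi_e:[q]\to[q]$ for each edge. A labelling of the vertices satisfies $e=(v,v')$ if $\chi_e$ sends the label of $v$ to the label of $v'$. We use the following theorem (Arora et al., 1998; Raz, 1998; Feige, 1998).

> For every $\epsilon_0>0$ there are $q$ and $d$ for which it is NP-hard to distinguish satisfiable instances from those in which no labelling satisfies more than a fraction $\epsilon_0$ of the edges.

Introduce a variable $x_{v,a}$ for each vertex $v$ and label $a$, and let $N$ be the number of variables. Write $Ax=y$ for the usual linear system
$$\sum_a x_{v,a}=1\quad\text{for all }v,\qquad \sum_{a:\,\chi_e(a)=a'}x_{v,a}=x_{v',a'}\quad\text{for all }e=(v,v')\text{ and }a'.$$
The indicator of a satisfying labelling solves it. The system has $O(N)$ rows, and
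$$\|A\|^2\le(q+1)(d+1),\qquad \|y\|^2\le N,\qquad |\mathcal E|\ge N/(2q).$$

**A base design.** In Sections 3.1–3.3, $\delta\in(0,1)$ is fixed and the posterior has rate $CsL$ on $\mathcal X(\delta)$. Put $k=\lfloor n^{1/5}\rfloor$ and
$$C_0=\sqrt{2C},\quad T=2C_0+3,\quad C_1=(T+1)(2T+2+C_0),\quad \kappa=\frac1{3b},\quad c=\frac{\kappa}{2T}.$$

Fix a matrix $X_0$ with $n_0=\lfloor n/2\rfloor$ rows such that $\|X_0\|^2\le10p/n$, any $n_0$ columns are linearly independent, and $X_0\in\mathcal X(\delta/4)$ after zero rows are appended. A matrix with iid $\mathsf N(0,1/n_0)$ entries has these properties with probability tending to one. Write $\mu=X_0\beta$, and let $x_j$ now denote the columns of $X_0$.

Let $U$ be a set of $Kk$ column indices, and let $\mathcal T\subset[0,T+1]$ be a finite set containing $T-1$ and $T$. Neither $K$ nor $\mathcal T$ depends on $n$. All $o(k)$ terms are for fixed $K$ and $\mathcal T$, and are uniform in everything else.

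Every true vector used below is supported on $U$ and has $\|X_0\beta^\star\|\le2(T+1)\sqrt{|U|L}$. By (2), a posterior draw then lies in
$$\mathcal B=\{\beta:\|\mu\|\le R\},\qquad R=(2T+2+\sqrt C)\sqrt{|U|L},$$
with probability tending to one.

**Words and scores.** For $\beta\in\mathcal B$ and $j\in U$, let $u_j=x_j^\top\mu/\sqrt L$. Round each $u_j$ to the nearest multiple of $L^{-1/4}$, and call the resulting vector $\omega$ the *word* of $\beta$. The vectors in $\mathcal B$ with a given word form its *cell*. We have $\|\omega\|^2=O(k)$ and $\|\omega-u\|^2=o(k)$, and there are $e^{O(k\log L)}$ words.

For a word whose cell has positive prior mass, let
$$w_\xi(\omega)=\frac1{\alpha L}\log\int_{\text{cell of }\omega}e^{\alpha\xi^\top\mu-\alpha\|\mu\|^2/2}\,\Pi(d\beta),\qquad w(\omega)=\mathsf E\,w_\xi(\omega),$$
where $\xi\sim\mathsf N_{n_0}(0,I)$. Other words are ignored.

The map $\xi\mapsto w_\xi(\omega)$ is $(R/L)$-Lipschitz. By Gaussian concentration, a deviation of $kL^{-1/4}$ from its mean has probability $e^{-\Omega(k\sqrt L)}$. Hence, with probability tending to one, $w_\xi=w+o(k)$ for all words simultaneously.

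Suppose that on the cell of each $\omega$ the log-likelihood is $\xi^\top\mu-\|\mu\|^2/2+L\{g(\omega)+o(k)\}$, up to a term free of $\beta$. On the event just described, the posterior conditioned on $\mathcal B$ gives this cell probability
$$\exp\big[\alpha L\{w(\omega)+g(\omega)-\max(w+g)+o(k)\}\big].\tag{4}$$
So, with probability tending to one, the word of a posterior draw maximizes $w+g$ up to $o(k)$.

For the design $X_0$ and the true vector $t\sqrt L\,1_B$, with $B\subset U$, the function $w+g$ and its maximum are
$$S_{B,t}(\omega)=w(\omega)+t\sum_{j\in B}\omega_j,\qquad F(B,t)=\max_\omega S_{B,t}(\omega).$$
We call $S_{B,t}$ the *score*, and write $F_0=\max w$.

### 3.2 Preliminary results

The first lemma contains everything we need to know about the prior. Its second part is the jump mentioned in Section 1: coordinates that are non-zero but small are costly.

**Lemma 1.** *For large $n$, the set $U$ can be chosen so that the following hold for all $B\subset U$, $t\in\mathcal T$ and words $\omega$.*

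*(i) $S_{B,t}(\omega)\le F(B,t)-\kappa\,\#\{j\notin B:\omega_j\ne0\}+o(k)$.*

*(ii) If $t\le T$, then $S_{B,t}(\omega)\le F(B,t)-\frac\kappa2\,\#\{j\in B:\omega_j\neq0,\ \omega_j<c\}+o(k)$.*

*(iii) $F(B,t)\le F_0+C_1|B|+o(k)$, and $F(B,T)\ge F_0+|B|-o(k)$.*

*Proof.* See Appendix A.1. ∎

The second lemma finds a large set of coordinates on which every on–off pattern is nearly optimal.

**Lemma 2.** *For every $\zeta>0$ there are $K$ and $\mathcal T$ such that, for large $n$ and $U$ as in Lemma 1, there exist*

- *a value $t\in\mathcal T\cap[0,T]$,*
- *sets $I\subset V\subset U$ with $|I|\ge k/(36C_1)$, and*
- *numbers $\theta_j\in[c,2C_1]$ for $j\in I$,*

*with the following property. For every $P\subset I$, some word $\omega$ satisfies*
$$\max_{j\in I}|\omega_j-\theta_j1(j\in P)|\le\zeta\quad\text{and}\quad S_{V,t}(\omega)\ge F(V,t)-\zeta|I|.$$

*Proof.* See Appendix A.2. ∎

### 3.3 Arbitrary priors

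**Theorem 1.** *Fix $b\ge1$, $\alpha\in(0,1]$, $\delta\in(0,1)$ and $C>0$. There is $\epsilon>0$ such that the following hold for every sequence of priors whose posterior has rate $Cs\log p$ on $\mathcal X(\delta)$.*

*(a) If the posterior has a sampler with accuracy $\epsilon\log p$, then $\mathrm{NP}\subset\mathrm{P/poly}$.*

*(b) Suppose also that $\mathsf E_{\beta^\star}\int\|X(\beta-\beta^\star)\|^2\,\Pi^n(d\beta)\le Cs\log p$ uniformly. If polynomial-size circuits satisfy (3) with $a=\epsilon\log p$ and with the posterior mean in place of $\beta$, then $\mathrm{NP}\subset\mathrm{P/poly}$.*

*Proof.* Let $c'=c/(2C_1)$, and take $q,d$ from the Label Cover theorem with $\epsilon_0=c'/4$. Put
$$\tau=\frac{\delta c^2}{4(q+1)(d+1)},\qquad \Delta=\frac{\min(\kappa/2,\ \tau c'^2/8)}{8qd},\qquad \zeta=\frac\Delta4,$$
and apply Lemma 2. The matrix $X_0$, the objects in Lemma 2, and the number $F(V,t)-F_0$ depend only on $n$. They are built into our circuit.

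Given an instance, take $n$ polynomially larger than its size. Replace the instance by disjoint copies, so that $|I|/2\le N\le|I|$, and identify its variables with elements of $I$. Let
$$\tilde A=\sqrt\tau\,A\,\mathrm{diag}(1/\theta_j),\qquad \tilde y=\sqrt\tau\,y.$$
We append zero columns to $\tilde A$ so that it acts on words. Note that $\|\tilde A\|^2\le\delta/4$.

*Step 1: a gap.* Define
$$\Phi=\max_\omega\{S_{V,t}(\omega)-\tfrac12\|\tilde A\omega-\tilde y\|^2\}.$$
If the instance is satisfiable, apply Lemma 2 with $P$ the support of a satisfying indicator. The penalty is at most $\delta\zeta^2|I|/8\le\zeta|I|$, so
$$\Phi\ge F(V,t)-\Delta|I|/2.\tag{5}$$

Now suppose that no labelling satisfies more than a fraction $\epsilon_0$ of the edges. Fix a word $\omega$ and put $x_j=\omega_j/\theta_j$. Call a variable *faulty* if $\omega_j\neq0$ and $\omega_j<c$. Call an equation of $Ax=y$ *faulty* if its error exceeds $c'/2$. Call an edge *clean* if its own equations, and the variables and equations of its endpoints, are not faulty.

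On a clean edge $e=(v,v')$, each variable is zero or at least $c'$. So each endpoint has between 1 and $2/c'$ labels with non-zero variables, and $\chi_e$ maps those of $v$ to those of $v'$. Choose one such label at random at each vertex. This satisfies each clean edge with probability at least $c'/2$, so at most half the edges are clean.

A fault affects at most $d$ edges. There are therefore at least $|\mathcal E|/(2d)\ge|I|/(8qd)$ faults. A faulty variable costs $\kappa/2$ by Lemma 1(ii), and a faulty equation costs $\tau c'^2/8$. Thus
$$\Phi\le F(V,t)-\Delta|I|+o(k).\tag{6}$$

*Step 2: a regression problem.* Let $\Gamma=\tilde AX_{0,U}^\top$. Form $X$ by stacking $X_0$, $\Gamma X_0$ and zero rows. There is room, since $\Gamma$ has $O(k)$ rows. Also $\|\Gamma\|^2\le(\delta/4)(1+\delta/4)$, so $X\in\mathcal X(\delta)$.

The matrix $I_{n_0}+\Gamma^\top\Gamma$ maps the span of $\{x_j:j\in V\}$ onto itself. We can therefore compute $\beta^\star$, supported on $V$, such that
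$$(I_{n_0}+\Gamma^\top\Gamma)X_0\beta^\star=\sqrt L\,\Big(t\sum_{j\in V}x_j+\Gamma^\top\tilde y\Big).$$
It obeys the norm bound of Section 3.1. For $\beta\in\mathcal B$,
$$L^{-1}(X\beta^\star)^\top X\beta=\ell(u):=t\sum_{j\in V}u_j+\tilde y^\top\tilde Au.$$

Generate data from (1) with true vector $r\beta^\star$, where $0\le r\le1$. Let $\xi$ and $\xi'$ be the noise in the first and second blocks. Up to a term free of $\beta$, the log-likelihood is
$$\xi^\top\mu-\tfrac12\|\mu\|^2+L\{r\ell(u)-\tfrac12\|\tilde Au\|^2\}+\xi'^\top\Gamma\mu.$$
With probability tending to one, the last term is $O(k\sqrt L)=o(kL)$ uniformly on $\mathcal B$. So (4) applies, and the relevant maximum is
$$\varphi(r)=\max_\omega\{w(\omega)+r\ell(\omega)-\tfrac12\|\tilde A\omega\|^2\}.$$

Completing the square gives $\varphi(1)=\Phi+\|\tilde y\|^2/2$. Applying (2) and (4) to $X_0$ with true vector zero gives a word with $w(\omega)\ge F_0-o(k)$ and $\|\omega\|^2=O(1)$. Hence $\varphi(0)=F_0+o(k)$. By (5) and (6), it is enough to estimate $\varphi(1)-\varphi(0)$ to within $\Delta|I|/5$.

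*Step 3: estimating the difference.* The function $\varphi$ is defined for all real $r$ and is $O(k)$-Lipschitz. Let $h=1/H$ for a fixed integer $H$. Any word that attains $\varphi(r)$ up to $o(k)$ satisfies $\varphi(r\pm h)\ge\varphi(r)\pm h\ell(\omega)-o(k)$. So, with probability tending to one, a posterior draw satisfies
$$\frac{\varphi(r)-\varphi(r-h)}h-o(k)\ \le\ \frac{(X\beta^\star)^\top X\beta}{L}\ \le\ \frac{\varphi(r+h)-\varphi(r)}h+o(k).\tag{7}$$

Under the assumption in (b), the middle term has second moment $O(k^2)$. By Cauchy–Schwarz, draws that violate (7) contribute $o(k)$ to its posterior mean, in probability. So the posterior mean also satisfies (7) with probability tending to one.

In either case, replacing $\beta$ by the computed $\tilde\beta$ changes the middle term by $O(\sqrt\epsilon\,k)$, with probability at least $2/3$. For each $r=h,2h,\dots,1$, simulate $O(\log H)$ independent data sets and take the median of the computed values. Sum these medians and multiply by $h$.

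The two sides of (7) telescope. With probability at least $2/3$, the result is therefore within $O((h+\sqrt\epsilon)k)+o(k)$ of $\varphi(1)-\varphi(0)$. For large $H$ and small $\epsilon$, this is less than $\Delta|I|/5$. So polynomial-size randomized circuits decide Label Cover, and Adleman's argument removes the randomness. ∎

**Remark 1.** The theorem does not depend on a demand for high precision. The permitted error is a constant fraction of the concentration radius. It therefore applies to Markov chain, variational and other approximations alike.

**Remark 2.** The non-zero coefficients in the hard problems are of order $\sqrt{\log p}$, the detection threshold. There is no conflict with mixing results that assume each signal is either clearly detectable or negligible.

The empirical prior of Martin, Mess and Walker depends on both $X$ and $Y$, but too weakly to escape the argument.

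**Corollary 1.** *Consider the empirical Bayes posterior of Martin, Mess and Walker (2017), with their complexity prior and fixed $\alpha\in(0,1)$ and $\gamma>0$. For every $\delta\in(0,1)$ there is $\epsilon>0$ such that, unless $\mathrm{NP}\subset\mathrm{P/poly}$, it has no sampler with accuracy $\epsilon\log p$ on the designs in $\mathcal X(\delta)$ that satisfy their rank condition.*

*Proof.* Their rank condition says that any $\mathrm{rank}(X)$ columns are linearly independent. Every design in the proof of Theorem 1 satisfies it and has rank $n_0$.

Their posterior gives model $S$ probability proportional to
$$\pi(S)(1+\alpha/\gamma)^{-|S|/2}e^{-\alpha\|Y-X_S\hat\beta_S\|^2/2},$$
and then draws $\beta_S\sim\mathsf N(\hat\beta_S,(\alpha+\gamma)^{-1}(X_S^\top X_S)^{-1})$. Their Theorems 1 and 2, whose bounds do not involve $X$, give rate $O(sL)$ and $|S|=O(s)$ with probability tending to one.

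Now replace $\alpha+\gamma$ by $\alpha$ in the conditional variance. Under the obvious coupling, this moves $X\beta$ by squared distance $O_P(s)=o_P(sL)$. So it preserves both the rate and, up to a constant factor, the accuracy of a sampler.

The modified distribution is the $\alpha$-posterior for the prior whose density on model $S$ is
$$\pi(S)\{\alpha/(2\pi(1+\alpha/\gamma))\}^{|S|/2}\det(X_S^\top X_S)^{1/2}.$$
This does not depend on $Y$. Passing from $X_0$ to $X$ multiplies each determinant by a factor between 1 and $\det(I_{n_0}+\Gamma^\top\Gamma)\le2^{|I|}$. That factor is absorbed by the error term in (4), so the proof of Theorem 1(a) applies. ∎

### 3.4 Independent priors

For iid priors, hardness persists well above the minimax rate. Here $\delta$ may depend on $n$.

**Theorem 2.** *Fix $b\ge1$ and $\alpha\in(0,1]$. There is a constant $K_0$ such that the following holds. Suppose that the prior is a probability measure with iid coordinates, and that the posterior has rate $s\rho^2$ on $\mathcal X(\delta)$, where*
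$$\rho\ge\sqrt{\log p}\qquad\text{and}\qquad K_0\,\rho/\log p\le\delta<1.$$
*If the posterior has a sampler with accuracy 1, then $\mathrm{NP}\subset\mathrm{P/poly}$.*

*Proof.* See Appendix A.3. ∎

For fixed $\delta$, this excludes every rate $o(s\log^2p)$. At the minimax rate, hardness already occurs when $\delta$ is of order $(\log p)^{-1/2}$.

## 4 A computable posterior

The difficulty above comes from large jumps. A prior on the integers can make all jumps equal to one, about a standard error. It then needs a penalty of order $\log p$ per unit to keep null coefficients at zero, and the resulting bias costs a factor $\log p$ in the rate.

**Theorem 3.** *Let $\delta\le1/24$ and $\alpha=1$. Give $\beta$ iid integer coordinates with $\Pi(\beta_j=i)\propto p^{-20|i|}$.*

*(a) The posterior has rate $O(s\log^2p)$ on $\mathcal X(\delta)$.*

*(b) There is a polynomial-time algorithm whose output law is within total variation distance $1/p$ of the posterior, on an event whose probability under (1) tends to one uniformly.*

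*Proof.* See Appendix A.4. ∎

The vector $\beta^\star$ need not be integer-valued, and neither the prior nor the algorithm uses $s$. By Theorems 2 and 3, for fixed $\delta\le1/24$ and assuming $\mathrm{NP}\not\subset\mathrm{P/poly}$, the best rate of a computable posterior with an iid prior is of order $s\log^2p$.

## 5 Discussion

On the standard class of well-conditioned designs, optimal point estimation is easy but optimal Bayesian inference is not. No choice of a fixed prior repairs this. To retain polynomial time on the whole class, one must accept a slower rate, let the prior depend substantially on $X$ or $Y$, or report something other than an approximation to the posterior.

The results have limits. They concern the worst design in $\mathcal X(\delta)$, and do not apply to a typical Gaussian matrix. The constants in Lemma 2 are very large, so Theorem 1 is an asymptotic statement. We have not determined whether a dependent prior can be computable at a rate strictly between $s\log p$ and $s\log^2p$. Nor have we treated priors with arbitrary dependence on the design.

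## A Proofs

### A.1 Proof of Lemma 1

*(i)* Draw the $Kk$ indices of $U$ independently and uniformly. They are distinct with probability tending to one.

Let $Q_{B,t}$ be the posterior conditioned on $\mathcal B$, for design $X_0$ and true vector $t\sqrt L\,1_B$. It depends only on $\xi$ and on the indices in $B$.

Fix $\beta\in\mathcal B$ and let $j$ be uniform. The event $\omega_j\ne0$ requires $|x_j^\top\mu|\ge L^{1/4}/2$. By Markov's inequality, its probability is at most $40R^2/(n\sqrt L)\le n^{-1/2}$ for large $n$. Writing $Z_B=\#\{j\notin B:\omega_j\ne0\}$, we get
$$\mathsf E\int n^{Z_B/2}\,dQ_{B,t}\le2^{Kk}.$$

Sum over $B$ and $t$, and use Markov's inequality again. There is an outcome $(U,\xi)$ for which the indices are distinct, (4) holds, and all these integrals are $e^{O(k)}$. Fix this $U$. Keeping a single cell in the integral gives
$$\alpha L\{S_{B,t}(\omega)-F(B,t)-o(k)\}+\tfrac12Z_B\log n\le O(k).$$
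Since $\alpha L\le b\log n$, this proves (i).

By (i), a maximizer of $S_{B,t}$ has $o(k)$ non-zero entries outside $B$. Since $\|\omega\|^2=O(k)$, their absolute values sum to $o(k)$. Consequently
$$F(B,t)\le F(B',t)+o(k)\quad\text{whenever }B\subset B'.\tag{8}$$

*(ii)* Let $D=\{j\in B:\omega_j\ne0,\ \omega_j<c\}$. Since $tc\le\kappa/2$, part (i) gives
$$S_{B,t}(\omega)\le S_{B\setminus D,t}(\omega)+\tfrac\kappa2|D|\le F(B\setminus D,t)-\tfrac\kappa2|D|+o(k).$$
Now apply (8).

*(iii)* Take $B$ non-empty, as the empty case is trivial. By (2) and (4), some $\beta\in\mathcal B$ satisfies $\|\mu-t\sqrt LX_01_B\|^2\le C|B|L$ and has a word $\omega$ with $S_{B,t}(\omega)\ge F(B,t)-o(k)$. Since $|B|/2\le\|X_01_B\|^2\le2|B|$,
$$(t/2-C_0)|B|-o(k)\le\sum_{j\in B}\omega_j\le(2t+C_0)|B|+o(k).$$
The upper bound and $w\le F_0$ give the first claim.

For the second claim, use the lower bound with $t=T-1$. It shows that $F(B,T)\ge F(B,T-1)+|B|-o(k)$. By (8), $F(B,T-1)\ge F_0-o(k)$. ∎

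### A.2 Proof of Lemma 2

Choose an integer $J$ with $\eta=T/J\le\zeta/(13C_1)$. Put $t_i=T-i\eta$ for $0\le i\le J$, and let $\mathcal T$ consist of $T-1$ and all the $t_i$ and $t_i+1$. Divide $[c,2C_1]$ into $Q$ intervals of length at most $\zeta$.

Define $k_0=k$ and $k_{i+1}=\Lambda_ik_i$, where $\Lambda_i$ is the least integer such that
$$\Lambda_i>4e\qquad\text{and}\qquad \Lambda_i\ge(Q+2)^{18C_1k_i/k}.$$
These ratios do not depend on $n$. Take $K=k_J/k$.

*Step 1: choosing $V$ and $t$.* Let
$$f_i=\min\{F(B,t_i):B\subset U,\ |B|=k_i\}.$$
By Lemma 1(iii), $f_0\ge F_0+k/2$ for large $n$. Also $f_J=F_0$, because $t_J=0$. So there is a first $i$ with $f_{i+1}\le f_i$, and for this $i$ we have $f_i\ge f_0$.

Let $V$ attain $f_{i+1}$, and put $t=t_{i+1}$ and $\Lambda=\Lambda_i$. Split $V$ into $k_i$ groups of size $\Lambda$. A *transversal* is a set containing one element from each group. Every transversal $B$ satisfies
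$$F(B,t_i)\ge\max\{F(V,t),\ F_0+k/2\}.\tag{9}$$

*Step 2: one nearly optimal word for each transversal.* For a transversal $B$, fix a maximizer $\omega$ of $S_{B,t_i}$. Let $O=\{j\in B:\omega_j\neq0\}$.

We have $S_{O,t_i}(\omega)=F(B,t_i)\ge F_0+k/2$. By Lemma 1(iii), $|O|\ge k/(3C_1)$. The same lemma at $t_i+1$ gives
$$\sum_{j\in B}\omega_j=S_{O,t_i+1}(\omega)-S_{O,t_i}(\omega)\le C_1|O|.\tag{10}$$

By Lemma 1(ii), only $o(k)$ entries in $O$ are below $c$, and their absolute values sum to $o(k)$. With (10), this shows that at least $|O|/3$ entries in $O$ lie in $[c,2C_1]$. Call these entries *moderate*.

By Lemma 1(i), the set $E=\{j\in V\setminus B:\omega_j\ne0\}$ has size $o(k)$, and its entries have absolute sum $o(k)$. So (9) and (10) give
$$S_{V,t}(\omega)\ge F(B,t_i)-\eta\sum_{j\in B}\omega_j-o(k)\ge F(V,t)-\eta C_1|O|-o(k).\tag{11}$$

*Step 3: shattering.* The *type* of $B$ records the set $E$. It also records, for each group, whether the chosen entry is moderate and, if so, which of the $Q$ intervals contains it. There are at most $(Q+1)^{k_i}e^{o(k)}\le(Q+2)^{k_i}$ types.

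Keep only the transversals of the most common type. They share a set of $g$ groups with moderate entries, and each of them satisfies $g\ge|O|/3\ge k/(9C_1)$. Their restrictions to these $g$ groups form at least
$$\Lambda^g(Q+2)^{-k_i}\ge\Lambda^{g/2}$$
distinct subsets of a set of size $\Lambda g$.

By the Sauer–Shelah lemma, a family on $\Lambda g$ points with VC dimension below $g/4$ has at most $(4e\Lambda)^{g/4}<\Lambda^{g/2}$ members. So our family shatters a set $I$ with $|I|\ge g/4\ge k/(36C_1)$. Each element of $I$ belongs to some retained transversal, so $I\cap E=\emptyset$. For $j\in I$, let $\theta_j$ be a point of the interval recorded for its group.

Given $P\subset I$, take a retained $B$ with $B\cap I=P$. Its word satisfies $|\omega_j-\theta_j|\le\zeta$ for $j\in P$. For $j\in I\setminus P$ we have $j\notin B\cup E$, so $\omega_j=0$. Finally $|O|\le12|I|$, so the loss in (11) is at most $13\eta C_1|I|\le\zeta|I|$. ∎

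### A.3 Proof of Theorem 2

Take $q,d$ from the Label Cover theorem with $\epsilon_0=1/2$. We then choose constants $\epsilon$, $M$, $K$ and $K_0$, in that order.

*Step 1: an inequality.* Let $h(x)=x\log x$ for $x>0$, and $h(x)=Mx$ for $x\le0$. For $x\in\mathbb R^N$, call a vertex $v$ *decided* if its vector $x_v$ is at $\ell_\infty$ distance less than $1/(10q)$ from a basis vector. Call an edge *clean* if both endpoints are decided and their labels satisfy it.

We claim there is $c_0=c_0(q,d)>0$ such that, for every $\epsilon>0$ and all sufficiently large $M$,
$$\sum_jh(x_j)-\frac M2\|Ax-y\|^2-\frac\epsilon4\|x\|^2\le\epsilon N-c_0\,\#\{\text{edges that are not clean}\}.\tag{12}$$

To see this, consider the contribution of one vertex,
$$\sum_ah(x_{v,a})-\frac M2\Big(\sum_ax_{v,a}-1\Big)^2-\frac\epsilon4\|x_v\|^2.$$
It tends to $-\infty$ as $\|x_v\|\to\infty$, uniformly in $M$. As $M\uparrow\infty$, it decreases to $-\infty$ off the probability simplex. On the simplex it is at most minus the entropy.

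By compactness, for large $M$ this contribution is at most $\epsilon$ everywhere, and at most $-c_1(q)<0$ at an undecided vertex. An unsatisfied edge with decided endpoints has an equation with error at least $4/5$. This proves (12) with $c_0=c_1/d$.

Fix $\epsilon=c_0/(200q)$, a corresponding $M$, and $K=3/\epsilon$.

*Step 2: one coordinate.* We use block diagonal designs. The first block is $n_0\times n_0$, and the second is a fixed realization of a normalized Gaussian matrix with restricted isometry constant $o(L^{-1/2})$. The posterior factorizes over the blocks.

When the first block is the identity, each of its coordinates has posterior
$$\nu_z(d\vartheta)\propto e^{\alpha z\vartheta-\alpha\vartheta^2/2}\pi(d\vartheta),$$
where $\pi$ is the marginal prior and $z\sim\mathsf N(\beta_j^\star,1)$. We draw two conclusions from (2) with $s=1$.

First take $\beta^\star=0$. The number of these coordinates exceeding 1 in absolute value is binomial, and is at most $\rho^2$ with probability tending to one. So its mean is at most $\rho^2+1$. Hence $\nu_{z_0}([-1,1]^c)\le n^{-1/2}$ for some $z_0\in[-1,1]$.

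Next take $\beta^\star=re_1$ with $r=2\rho$ or $r=5\rho$. Then $\nu_{z_r}([r-\rho,r+\rho])\ge1/2$ for some $z_r\in[r-1,r+1]$.

Use the bins $I_0=[-1,1]$, $I_i=(i-1,i]$ for $i\ge2$, and $I_i=[i,i+1)$ for $i\le-2$. Put
$$w_t(i)=\alpha^{-1}\log\{\nu_t(I_i)/\nu_t(I_0)\}.$$
Its derivative in $t$ is a difference of two conditional means. This derivative lies in $[i-2,i+1]$ for $i\ge2$, and is at most $2-|i|$ for $i\le-2$. Also $w_{z_0}(i)\le-\kappa L$ for $i\neq0$, where $\kappa=1/(3b)$. So, for $t\ge1$,
$$w_t(i)\le\begin{cases}-\kappa L+(t+1)(i+1),&i\ge2,\\-\kappa L-(t-1)(|i|-2),&i\le-2.\end{cases}\tag{13}$$

*Step 3: a large jump.* Let $\Psi(i)=Ki\log i$. Let $t^\ast$ be the least $t\ge1$ at which $w_t(i)\ge\Psi(i)$ for some $2\le i\le7\rho$, and let $\theta$ be such an $i$.

Since $\rho\le L/K_0$, (13) shows that $t=1$ does not qualify when $K_0$ is large. On the other hand, some $i\in[\rho,3\rho+1]$ has $w_{z_{2\rho}}(i)\ge-O(\log\rho)$. For this $i$,
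$$w_{3\rho}(i)\ge(\rho-1)(i-2)-O(\log\rho)\ge\Psi(i).$$
Thus $1<t^\ast\le3\rho$, $w_{t^\ast}(\theta)=\Psi(\theta)$, and $w_{t^\ast}(i)\le\Psi(i)$ for $2\le i\le7\rho$.

The last inequality also holds for $i>7\rho$. Indeed, $\nu_z(I_i)\le\nu_z([4\rho,6\rho])$ at $z=z_{5\rho}$, and hence at the smaller value $z=t^\ast$. Therefore $w_{t^\ast}(i)\le\Psi(6\rho+1)+O(\log\rho)\le\Psi(i)$.

By (13), $(t^\ast+1)(\theta+1)\ge\kappa L+\Psi(\theta)$. Put $t=t^\ast-K\log\theta$. It follows that
$$\theta\ge\frac{\kappa L}{4\rho},\qquad t+1\ge\frac{\kappa L-K\log\theta}{\theta+1}\ge\frac{\kappa L}{8\rho}.$$
Both quantities exceed any prescribed constant if $K_0$ is large. The derivative bounds and (13) now give
$$w_t(\theta)\ge-K\log\theta,\qquad w_t(i)\le K\theta\,h(i/\theta)+2K\log\theta\quad\text{for every bin }i.\tag{14}$$

*Step 4: the reduction.* Build $t$, $\theta$ and the second block into the circuit. Given an instance, take $n$ with $N\le n^{1/4}$. Alter the first block so that its first $N$ columns remain orthogonal to the others and have Gram matrix
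$$G=I+(2K/\theta)(MA^\top A+\epsilon I).$$
Since $\theta\ge\kappa L/(4\rho)$, the design lies in $\mathcal X(\delta)$ for large $K_0$.

Support $\beta^\star$ on these columns, with $G\beta^\star=t1+2KMA^\top y$. The posterior of these $N$ coordinates has density, relative to $\nu_t^{\otimes N}$, proportional to
$$\exp\{\alpha\xi'^\top\beta-\alpha K\theta\,\mathcal P(\beta/\theta)\},\qquad \mathcal P(x)=M\|Ax-y\|^2+\epsilon\|x\|^2.$$
Here $\xi'\sim\mathsf N(0,G)$, so $\|\xi'\|\le2\sqrt N$ with probability tending to one.

Consider the product of bins with indices $\theta x_1,\dots,\theta x_N$. On this cell $\|\beta/\theta-x\|\le\sqrt N/\theta$, so
$$\tfrac12\mathcal P(x)-O(N/\theta^2)\le\mathcal P(\beta/\theta)\le2\mathcal P(x)+O(N/\theta^2),$$
$$\frac{|\xi'^\top\beta|}{K\theta}\le\frac\epsilon8\|x\|^2+\epsilon N+O(N/\theta).$$

Normalize $\nu_t$ to give $I_0$ mass one, and take $\theta$ large. By (14), the logarithm of the cell's mass, divided by $\alpha K\theta$, is at most
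$$\sum_jh(x_j)-\frac M2\|Ax-y\|^2-\frac{3\epsilon}8\|x\|^2+2\epsilon N.$$
If $x$ is the indicator of a satisfying labelling, the same quantity is at least $-5\epsilon N$. Moreover, summing over cells,
$$\sum_xe^{-\alpha K\theta\epsilon\|x\|^2/8}\le\{O(\sqrt\theta)\}^N\le e^{\alpha K\theta\epsilon N}.$$

Suppose that the instance is satisfiable. By (12), the posterior probability that a quarter or more of the edges are not clean is at most
$$\exp\{\alpha K\theta(9\epsilon N-c_0|\mathcal E|/4)\}\le e^{-16\alpha K\theta\epsilon N}\to0.$$

Simulate $Y$, run the sampler, and label each vertex by its largest coordinate in $\tilde\beta$. On the event in (3), $\|\tilde\beta/\theta-x\|\le2\sqrt N/\theta$. So all but $O(N/\theta^2)$ decided vertices receive the label given by $x$. For large $\theta$, more than half the edges are then satisfied.

This happens with probability at least $2/3-o(1)$ for satisfiable instances, and never for instances of the other kind. Hence $\mathrm{NP}\subset\mathrm{P/poly}$. ∎

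### A.4 Proof of Theorem 3

Let $\lambda=20L$, and work on the event $\|X^\top\xi\|_\infty\le\lambda/4$, whose probability tends to one. Let $\hat\beta$ minimize $\frac12\|Y-X\beta\|^2+\lambda\|\beta\|_1$. The standard lasso bound under restricted isometry (Bickel et al., 2009) gives $\|X(\hat\beta-\beta^\star)\|^2=O(\lambda^2s)$.

We use one counting fact. If $\|X(\beta'-\beta^\star)\|^2=O(\lambda^2s)$, then
$$\#\{j:|x_j^\top(Y-X\beta')|>\lambda/2-1\}=O(s).\tag{15}$$
Indeed, each such $j$ has $|x_j^\top X(\beta^\star-\beta')|>\lambda/5$, and any $m$ columns of $X$ have operator norm at most $\sqrt2$.

*Step 1: concentration.* Let $g=X^\top(Y-X\hat\beta)$ and $H_0=\{j:|g_j|>\lambda/2\}$. Then $H_0$ contains the support of $\hat\beta$, and $|H_0|=O(s)$ by (15). By the lasso optimality conditions, the posterior mass function is proportional to
$$\exp\Big\{-\tfrac12\|X(\beta-\hat\beta)\|^2-\sum_j(\lambda|\beta_j|-g_j\beta_j)\Big\}.$$
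Every term in the sum is non-negative, and is at least $\lambda|\beta_j|/2$ for $j\notin H_0$. Rounding $\hat\beta$ toward zero gives a point of weight at least $e^{-|H_0|}$.

For $H\supset H_0$, let $\mathsf E_H$ denote expectation under the posterior restricted to vectors supported on $H$. Sum first over the coordinates in $H_0$, which contribute a Gaussian sum of size $e^{O(s)}$. This gives
$$\mathsf E_H\exp\Big\{\tfrac14\|X(\beta-\hat\beta)\|^2+\tfrac\lambda4\|\beta_{H_0^c}\|_1\Big\}\le e^{O(s)}(1+3p^{-5})^p=e^{O(s)}.\tag{16}$$
Taking $H=\{1,\dots,p\}$ and using Markov's inequality proves (a). By Jensen's inequality, the means $\bar\beta_H=\mathsf E_H\beta$ satisfy $\|X(\bar\beta_H-\hat\beta)\|^2=O(s)$.

*Step 2: sampling on a small set.* Let $|H|\le m$, and consider any linear exponential tilt of the restricted posterior. Write $X_H^\top X_H=(1+\delta)I-J$, so that $0\preceq J\preceq2\delta I$. Use the identity
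$$e^{\beta^\top J\beta/2}=\mathsf E\,e^{\beta^\top J^{1/2}z},\qquad z\sim\mathsf N(0,I),$$
to introduce an auxiliary variable $z$.

Given $z$, the coordinates of $\beta$ are independent. Their log mass functions have second differences at most $-1$. Comparing with the mode shows that each conditional variance is at most $2\sum_{i\ge1}i^2e^{-i(i-1)/2}<6$.

The negative log density of $z$ therefore has Hessian between $(1-12\delta)I\succeq I/2$ and $I$. Such a density can be sampled in time polynomial in the dimension and the inverse total variation error (Dalalyan, 2017). So the restricted posterior can be sampled too.

The Brascamp–Lieb inequality for $z$ and the law of total variance give
$$\mathrm{Cov}(\beta)\preceq(6+2\cdot36\cdot2\delta)I\preceq12I\quad\text{for every tilt.}\tag{17}$$

*Step 3: coordinates outside $H$.* Let $|H|\le m/2$ and $f(H)=X^\top(Y-X\bar\beta_H)$. Let $v$ be an integer vector supported outside $H$, with at most $m/2$ non-zero entries. The posterior weight of $\{\beta_{H^c}=v\}$, relative to that of $\{\beta_{H^c}=0\}$, is
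$$e^{f(H)^\top v-\lambda\|v\|_1-\|Xv\|^2/2}\;\mathsf E_He^{-(Xv)^\top X(\beta-\bar\beta_H)}\le e^{f(H)^\top v-\lambda\|v\|_1}.\tag{18}$$
The inequality holds because (17) and restricted isometry bound the expectation by $e^{6\delta^2\|v\|^2}\le e^{\|Xv\|^2/2}$.

If $|f_j(H)|\le3\lambda/4$ on the coordinates involved, the right side of (18) sums to $O(p^{-4})$ over $v\ne0$. This remains true when each term is multiplied by $\|v\|_1$.

Now let $B$ be disjoint from $H$, with $|B|\le m/2$. Let $e_B$ have entries $(|f_j(H)|-3\lambda/4)_+$ for $j\in B$. We claim that
$$\|\bar\beta_{H\cup B}-\bar\beta_H\|\le12\|e_B\|+O(p^{-4}).\tag{19}$$

To prove this, tilt the posterior restricted to $H\cup B$ so as to clip each $f_j(H)$, $j\in B$, to $[-3\lambda/4,3\lambda/4]$. The tilt has norm $\|e_B\|$, so by (17) it moves the mean by at most $12\|e_B\|$. After the tilt, (18) gives $\mathsf E\|\beta_B\|_1=O(p^{-4})$. By (17) again, the conditional mean of the coordinates in $H$, given $\beta_B$, is within $12\delta\|\beta_B\|$ of $\bar\beta_H$. This proves (19).

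*Step 4: the algorithm.* Start from $H_0$. Given $H_r$, use Step 2 and medians of sample means to estimate every $f_j(H_r)$ to within 1. The total failure probability can be kept below $p^{-2}$. Form $H_{r+1}$ by adding each $j$ whose estimate exceeds $\lambda/2$ in absolute value.

By (15), each round adds $O(s)$ indices. So $|H_r|\le m/2$ throughout $O(\log n)$ rounds.

Let $d_r=\|\bar\beta_{H_{r+1}}-\bar\beta_{H_r}\|$, and note that $d_0=O(\sqrt s)$. Outside $H_{r+1}$ we have $|f_j(H_r)|\le\lambda/2+1$. On any $m/2$ such coordinates, restricted isometry shows that $f(H_{r+1})-f(H_r)$ has norm at most $\delta d_r$. Hence (19) gives
$$d_{r+1}\le12\delta\,d_r+O(p^{-4})\le d_r/2+O(p^{-4}).$$

After $O(\log n)$ rounds we have $d_r\le1$. Then $H=H_{r+1}$ satisfies $|f_j(H)|\le3\lambda/4$ for all $j\notin H$. By (18), vectors with between 1 and $m/2$ non-zero entries outside $H$ have posterior mass $O(p^{-4})$. By (16), vectors with more such entries have mass at most $e^{O(s)-\lambda m/8}$. A draw from the posterior restricted to $H$, obtained by Step 2, therefore proves (b). ∎
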